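\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\hT}{\widehat{T}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title[Lens space fillings and toroidal fillings]
{Lens space fillings and toroidal fillings are at distance at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a hyperbolic $3$-manifold has one Dehn filling which is a lens space and another which contains an essential torus.
Gordon conjectured that the distance between the two slopes is at most $3$, a value attained by infinitely many manifolds.
He proved the bound $5$, and Lee lowered it to $4$.
We prove the conjecture by showing that distance $4$ does not occur.
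\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact orientable hyperbolic $3$-manifold whose boundary is a torus.
Given a slope $\gamma$ on $\partial M$, we write $M(\gamma)=M\cup V_\gamma$ for the Dehn filling in which $\gamma$ is the meridian of the solid torus $V_\gamma$.
The \textit{distance} $\Delta(\alpha,\beta)$ of two slopes is their geometric intersection number.

Gordon \cite{G3} tabulated the largest possible distance $\Delta(X_1,X_2)$ between fillings of types $X_1$ and $X_2$.
The six types are defined by the presence of an essential sphere, disk, annulus or torus ($S,D,A,T$), or of a Heegaard sphere or torus ($S^H,T^H$).
He had to leave two entries open.
One of them amounts to the cabling conjecture.
The other is $\Delta(T,T^H)$, which compares a toroidal filling with a lens space filling, and its conjectured value is $3$.
Infinitely many manifolds realize distance $3$ \cite[Theorem 3.4]{G3}.
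Gordon \cite{G2} proved that $\Delta(T,T^H)\le 5$, and Lee \cite{L} that $\Delta(T,T^H)\le 4$.
The bound $3$ is known when the lens space is $L(2,1)$ \cite{JLOT}, when the torus meets the filling solid torus once \cite{B}, and for fillings of the minimally twisted $5$-chain link \cite{R}.
We establish it in general.

\begin{theorem}\label{thm:main}
Let $M$ be a hyperbolic $3$-manifold whose boundary is a torus.
If $M(\alpha)$ is a lens space and $M(\beta)$ contains an essential torus, then $\Delta(\alpha,\beta)\le 3$.
Consequently $\Delta(T,T^H)=3$.
\end{theorem}

This answers \cite[Question 2.1]{G3}.
The bound is already known if $M(\alpha)$ is $S^3$ \cite{GL1} or $S^2\times S^1$ \cite{O,W}.
By Lee's theorem, it remains to exclude distance $4$ when $\pi_1M(\alpha)$ is finite cyclic.

We start from the key idea of Lee and Teragaito \cite[Lemma 2.4]{LT}, which builds on \cite{GL1}.
A neighborhood of a minimal surface together with suitable faces of an intersection graph is bounded by inessential tori, so black and white faces together account for the whole manifold.
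They used this to bound the number of boundary tori.
For us it shows that $M(\beta)$ is Seifert fibered or that $M$ comes from the $5$-chain link (Lemmas \ref{lem:key} and \ref{lem:key2}), and both are impossible.
This limits the parallelism in the two graphs.
On the other hand, the graph on a Heegaard torus can be made to have a large face (Lemma \ref{lem:large}), much as thin position produces an almost normal octagon \cite{Th}.
That face makes our Euler characteristic inequalities strict.

Section \ref{sec:pre} develops these tools.
Section \ref{sec:par} uses Reidemeister torsion to treat the case where all vertices on the essential torus are parallel, and Section \ref{sec:two} treats a separating torus with two vertices.
Section \ref{sec:generic} disposes of the other cases, apart from one configuration with four vertices, which is excluded in Section \ref{sec:four}.

\section{Preliminaries}\label{sec:pre}

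From now on we suppose that $L=M(\alpha)$ is a lens space with finite fundamental group, that $Y=M(\beta)$ is toroidal, and that $\Delta(\alpha,\beta)=4$.
Let $M_5$ be the exterior of the minimally twisted $5$-chain link.

\begin{lemma}\label{lem:known}
\begin{itemize}
\item[(1)] $Y$ is irreducible.
\item[(2)] If $Y$ has a separating essential torus, then $Y$ is not Seifert fibered.
\item[(3)] $Y$ does not contain two disjoint Klein bottles.
\item[(4)] $M$ is not a Dehn filling of $M_5$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Theorems 1.2(1) and 1.5(1)]{BZ}, a cyclic filling is at distance at most one from a reducible filling, and from a Seifert filling which has no fibration over a sphere with exactly three cone points.
A manifold with such a fibration has no separating essential torus.
This gives (1) and (2).
Since $\alpha\equiv\beta \pmod 2$, the group $H_1(Y;\Z/2)\cong H_1(L;\Z/2)$ is cyclic, which gives (3).
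By \cite[Theorem 1(ii)]{R}, which rests on the computer-assisted classification in \cite{MPR}, no hyperbolic filling of $M_5$ has a lens space slope and a toroidal slope at distance greater than $3$.
This gives (4).
\end{proof}

Let $K$ be the core of $V_\beta$.
Choose an essential torus $\hT\subset Y$ which meets $V_\beta$ in the least possible number $t$ of meridian disks.
Call these $v_1,\dots,v_t$ in order along $K$, with indices modulo $t$, and let $A_i\subset\partial M$ be the annulus from $v_i$ to $v_{i+1}$.
When $\hT$ separates, we color its sides black and white.
The surface $T=\hT\cap M$ is incompressible and boundary-incompressible.
In the universal cover of $M$, we call the lifts of $T$ \textit{sheets} and the lifts of $\partial M$ \textit{horospheres}. Then
\begin{equation}\label{eq:sheet}
\text{a sheet is simply connected and meets a horosphere in at most one line.}
\end{equation}

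Let $\hQ$ be a Heegaard torus of $L$ meeting $V_\alpha$ in meridian disks $u_1,\dots,u_q$, with $q>0$, and put $Q=\hQ\cap M$.
We call $Q$ \textit{good} if it is transverse to $T$, the boundaries meet minimally, every arc of $Q\cap T$ is essential in $T$ (hence in $Q$), and no circle of $Q\cap T$ bounds a disk in $Q$.
The arcs are then the edges of graphs $G_Q\subset\hQ$ and $G_T\subset\hT$, with vertices $u_j$ and $v_i$ of valence $4t$ and $4q$.
An end of an edge has \textit{label} $i$ if it lies on $v_i$.
Each corner of a face of $G_Q$ spans some $A_i$.
\textit{Bigons} and \textit{triangles} are disk faces with two and three sides.

Two vertices are \textit{parallel} if the core crosses the torus in the same direction at both.
We call an edge \textit{positive} if it joins parallel vertices \textit{of $G_T$}, and \textit{negative} otherwise.
By the parity rule \cite{CGLS}, the negative edges are exactly those joining parallel vertices of $G_Q$.
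So every face of $G_Q$ has an even number of positive sides.

\begin{lemma}\label{lem:large}
There is a good $Q$ such that $G_Q$ has a \textup{large} face, that is, a face which is not a disk with at most five sides.
\end{lemma}

\begin{proof}
The core of $V_\alpha$ cannot be isotoped onto a Heegaard torus, because $M$ is hyperbolic.
Put it in thin position.
Gabai's argument \cite[Section 4]{Ga} (see also \cite{G2}) gives a thick level which is good once trivial circles are removed.
A thick level has a \textit{bridge disk}: a disk $D\subset M$ whose boundary consists of the arc $D\cap Q$ and an arc spanning an annulus of $\partial M-\partial Q$.
We require the latter arc to miss $T$.
Choose a good $Q$ and a bridge disk $D$ with $|D\cap T|$ minimal, and suppose that there is no large face.
Then $Q\cap T$ has no circles, and neither has $D\cap T$, by the usual exchange of disks.

Suppose that $D\cap T\ne\emptyset$.
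Let $D'\subset D$ be an outermost disk missing $\partial M$, bounded by an arc $\gamma$ in a face $g$ of $G_T$ and an arc $\delta$ in a face of $G_Q$.
If both ends of $\delta$ lie on one edge, then $\delta$ cuts a disk without corners from its face.
By incompressibility $\gamma$ does likewise, and an exchange of disks reduces $|D\cap T|$.
So $\delta$ joins two different edges.
Pushing $Q$ across $D'$ reduces $|D\cap T|$ and creates no circle, so it must create a one-sided disk face of $G_T$.
The move cuts $g$ along $\gamma$ and joins by a band the faces across the two edges.
The latter faces lie on the other side of $Q$, so they differ from $g$.
It follows that $\gamma$ cuts from $g$ a disk with just one corner.
The union of this disk and $D'$ can be pushed off $T$ to give a bridge disk, contrary to minimality.

Thus $D\cap Q$ lies in a face of $G_Q$ and joins corners at two antiparallel vertices.
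It cuts the face into two parts.
Lift the union of $D$ and one part to the universal cover.
The first and last edges of that part then end on the same line of a horosphere.
By \eqref{eq:sheet}, the part has at least three edges.
So the face has at least six sides, a contradiction.
\end{proof}

We fix such a $Q$.
By a \textit{$K$-band} we mean an annulus or M\"obius band $A\subset Y$ such that $A\cap\hT=\partial A$ is essential in $\hT$, $A$ abuts $\hT$ from one side only, and $A\cap K$ is a non-empty union of spanning arcs of $A$.
The next two lemmas are our versions of \cite[Lemma 2.4]{LT}.

\begin{lemma}\label{lem:key}
If there is a $K$-band $A$, then $\hT$ separates, and the complement of $N(\hT\cup A)$ in the side containing $A$ consists of solid tori.
A black $K$-band and a white $K$-band have different slopes on $\hT$.
\end{lemma}

\begin{proof}
Each boundary torus of $N(\hT\cup A)$ on the side of $A$ meets $K$ fewer than $t$ times, so it compresses.
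It contains a curve which is non-trivial in $\pi_1Y$, so it bounds a solid torus, and this solid torus cannot contain $\hT$.
Hence $\hT$ separates, and the side containing $A$ is Seifert fibered with $\partial A$ a union of fibers.
Two $K$-bands of opposite colors and equal slopes would contradict Lemma \ref{lem:known}(2).
\end{proof}

\begin{lemma}\label{lem:key2}
Let $\hS$ be $\hT$ or $\hQ$. Suppose that it separates and meets the core $K'$ of the filling solid torus in two points.
Let $a,b,c$ be arcs joining these points which cut $\hS$ into a disk.
Then $a\cup b$ and $b\cup c$ do not bound M\"obius bands on opposite sides of $\hS$, each meeting $K'$ in a spanning arc.
\end{lemma}

\begin{proof}
Suppose that they do.
Push the first band off $K'$, so that its boundary $a_1$ passes through the two corners between $a$ and $b$.
The arc of $K'$ on this side now spans the frontier annulus of a neighborhood of the band.
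This annulus cuts the side into two solid tori (for $\hT$, use Lemma \ref{lem:key}).
Drill out their cores, and do the same on the other side, where the pushed band has boundary $c_1$.
Let $a_2$ and $c_2$ be essential curves in $\hS$ missing $a\cup b$ and $b\cup c$, respectively.
Each $a_i$ meets each $c_j$ once, and $b$ runs diagonally through $a_1\cap c_1$.

View $\hS$ as a Heegaard torus of $S^3$, with the $a_i$ longitudes of one solid torus and the $c_j$ longitudes of the other.
Push these curves into the respective solid tori. They form the minimally twisted $4$-chain link.
Add the circle which follows $b$ over $a_1$ and returns under $c_1$.
Our drilled manifold is the exterior of the resulting link: match the two frontier annuli, with their spanning arcs, to those of the model, and extend over the four pieces $T^2\times I$.
Up to a reflection, which exchanges the two diagonals, the added circle surrounds the clasp of $a_1$ and $c_1$.
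The full twist along it which undoes the clasp yields the minimally twisted $5$-chain link (compare \cite{GL2,MPR}).
This contradicts Lemma \ref{lem:known}(4).
\end{proof}

A maximal set of mutually parallel edges is called a \textit{family} in $G_Q$ and a \textit{bundle} in $G_T$.
The \textit{size} of a family is its number of edges, and the \textit{size} of a side of a face of $G_Q$ is the size of its family.
The \textit{weight} of a bundle is its number of edges divided by $q$.
Two bundles form a \textit{step} if they contain the two edges of a bigon of $G_Q$.
The step leaves each of its bundles on the side of $T$ where the bigon lies.
The sequences of steps below are a combinatorial form of the characteristic subsurfaces of \cite{BCSZ,BGZ}.

\begin{lemma}\label{lem:ladder}
\begin{itemize}
\item[(1)] A bundle has at most one step on each side. The steps arrange the bundles into maximal sequences $E_1,\dots,E_n$ of distinct bundles, called \textup{ladders}. In particular, no two edges are parallel in both graphs.
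\item[(2)] The bundle containing an edge of a triangle of $G_Q$ has no step on the side of that triangle.
\end{itemize}
\end{lemma}

\begin{proof}
Lift an edge to an arc joining horospheres $H$ and $H'$.
A bigon on a given side leads to an arc joining the next lines of $H$ and $H'$ on that side.
By \eqref{eq:sheet}, this determines its bundle.
Successive steps give arcs from $H$ to $H'$ in distinct sheets.
No non-trivial covering translation preserves $\{H,H'\}$, so no bundle is repeated.

If (2) failed, the other two sides of the lifted triangle would lie in one sheet, and the corner between them would violate \eqref{eq:sheet}.
\end{proof}

Direct the edges of a ladder coherently, and write $(i,j)$ for an edge with tail label $i$ and head label $j$.
The successive bundles have the form $(i,i+k)$ in a positive ladder and $(i,c-i)$ in a negative ladder, where $i$ increases by one at each step.
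Choose one bigon for each step and slide its edges within their bundles.
This gives an embedded \textit{strip}, with its two ends on $\partial M$, which meets $T$ in one edge from each bundle of the ladder.
Likewise, the edges of a bundle lie in a strip in $T$ which crosses $Q$.
The following is a form of the Gordon--Litherland argument (\cite[Section 5]{GLi}, \cite[Lemmas 2.3 and 4.2]{G1}).
We prove it because $Q$ is not essential.

\begin{lemma}\label{lem:strip}
Let $(\Sigma,s)$ be $(T,t)$ or $(Q,q)$.
Let $e_1,\dots,e_n$ be the successive edges of a strip crossing $\Sigma$, where $e_i$ runs from vertex $i$ of $\hS$ to the parallel vertex $i+k$.
\begin{itemize}
\item[(1)] A cycle formed from at most $s$ successive $e_i$, or from some of them, does not bound a disk in $\hS$ without interior vertices.
\item[(2)] If $n>s$, then $\gcd(k,s)=1$, so all vertices of $\hS$ are parallel.
\end{itemize}
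\end{lemma}

\begin{proof}
(1) Suppose that there is such a disk. As there are no trivial loops, we may take $0<k<s$.
In the cycle, $e_i$ is followed by $e_{i+k}$ or $e_{i+k-s}$, and all corners of the disk run in the same direction on $\partial M$.
Fix a lift of the strip, joining $H$ to $H'$.
A corner determines the covering translation which takes this lift to the next one around the lifted disk. It sends $H$ to $H'$.
We can slide a corner along the ends of the strip, raising both indices together, without changing this translation.
So only two translations $g,h$ occur, one for each kind of corner.
They are distinct, since they shift the lines over $\partial\Sigma$ by amounts differing by $s$.

The disk gives a relation in $g$ and $h$ which records an orbit of $i\mapsto i+k$ on $\Z/s$.
Such a word is primitive in the free group of rank two \cite{OZ}, so $\langle g,h\rangle$ is cyclic.
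Then $g$ commutes with the parabolic element $g^{-1}h$, which preserves $H$.
Hence $gH=H$, which is absurd.

(2) The edges $e_1,\dots,e_s$ form $d=\gcd(k,s)$ disjoint cycles containing all vertices.
They are essential, since an innermost inessential one would contradict (1).
The same holds for $e_2,\dots,e_{s+1}$.
If $d\ge2$, the cycle containing $e_1$ lies, together with $e_{s+1}$, in an annulus with no other vertices.
Then $e_1$ and $e_{s+1}$ are parallel in $\Sigma$, contrary to Lemma \ref{lem:ladder}(1).
\end{proof}

An \textit{$S$-step} is a negative step whose bigons have both corners in the same $A_i$.
Its two bundles form a cycle through $v_i$ and $v_{i+1}$, which we call an \textit{$S$-cycle}.
Extending a bigon radially to $K$ gives a M\"obius band bounded by this cycle.
Since $Y$ contains no projective plane, the cycle is essential and the band is a $K$-band.
A ladder or a family is \textit{doubled} at $x$ if $x$ occurs both as a tail label and as a head label in it, and \textit{single} at $x$ if $x$ occurs in just one of these ways.

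\begin{lemma}\label{lem:bounds}
\begin{itemize}
\item[(1)] Every bundle has weight at most $1$.
\item[(2)] If $\hT$ is non-separating, there is no $S$-step, and no negative ladder is doubled at any label.
\item[(3)] Let $\hT$ be separating and $t\ge4$. An $S$-step is the first or last step of its ladder. A negative ladder is doubled only at the vertices of its $S$-steps. A cycle of positive bundles is inessential if each of them is followed by two further bundles in its ladder.
\item[(4)] Unless all vertices of $G_T$ are parallel, a ladder has at most $t$ bundles.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $e_1,\dots,e_{q+1}$ be successive edges of a bundle.
Since $\hQ$ separates, Lemma \ref{lem:strip}(2) shows that they are not negative.
So $e_i$ joins $u_i$ to $u_{c-i}$ with $c$ odd, and $e_1,\dots,e_q$ form $q/2$ cycles of length two on $\hQ$.
These are essential, as an innermost inessential one would be a pair of parallel edges.
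If $q\ge4$, the three edges joining $u_1$ to $u_{c-1}$ lie in an annulus with no other vertices, so two of them are parallel in $G_Q$, a contradiction.
If $q=2$, then $e_1,e_2,e_3$ cut $Q$ into a disk, so $Q\cap T$ has no circles.
The two rectangles between these edges in $T$ then give M\"obius bands forbidden by Lemma \ref{lem:key2}.

(2) Suppose that a negative ladder has a bundle with tail $x$ and a bundle with head $x$.
A bundle midway between them would consist of loops, so there is a step midway between them, and it is an $S$-step.
By Lemma \ref{lem:key}, an $S$-step forces $\hT$ to separate.

(3) The bigons of two steps flanking an $S$-step would form an annular $K$-band with the slope of the $S$-cycle and the opposite color.
With the proof of (2), this gives the first two claims.
An essential cycle as in the last claim would give, through its two successive steps, a black and a white annular $K$-band of the same slope.

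(4) For positive ladders, apply Lemma \ref{lem:strip}(2).
A negative ladder $E_1,\dots,E_{t+1}$ has a bundle whose head label is the tail label of both $E_1$ and $E_{t+1}$.
So $\hT$ separates.
If $t\ge4$, that bundle would be next to both $E_1$ and $E_{t+1}$ by the proof of (3), which is impossible.
If $t=2$, both steps are $S$-steps, contrary to Lemma \ref{lem:key2}.
\end{proof}

Let $\nu$ be the number of families.
In the sums below, $f$ runs over the faces of $G_Q$ other than bigons, and $n(f)$ is the number of sides.
We have $\sum n(f)=2\nu$ and $\sum\chi(f)=\nu-q$.
Because of the large face, $\sum(n(f)-3\chi(f))>0$, that is,
\begin{equation}\label{eq:nu}
\nu<3q.
\end{equation}
Let $c_x(f)$ be the number of ends with label $x$ in the families of the sides of $f$, added over these sides.
Then $\sum c_x(f)=8q$, and so
\begin{equation}\label{eq:sum}
\sum_f\bigl(c_x(f)-4n(f)+8\chi(f)\bigr)=0.
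\end{equation}

\begin{lemma}\label{lem:count}
Suppose that not all vertices of $G_T$ are parallel.
\begin{itemize}
\item[(1)] For each label $x$, a ladder contains at most $q$ families doubled at $x$, and at least two ladders are doubled at $x$.
\item[(2)] Every vertex of $G_T$ meets a negative edge.
\item[(3)] $G_Q$ has a triangle whose sides have total size greater than $2t$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bounds}(4), a family has at most two ends with label $x$.
So at least $4q-\nu>q$ families are doubled at $x$.
Within one ladder, each of them uses an edge of the unique bundle with tail $x$.
Now (1) follows from Lemma \ref{lem:bounds}(1).

Since $c_x(f)\le 2n(f)$, only triangles can contribute positively to \eqref{eq:sum}, while the large face contributes negatively.
Hence some triangle has $c_x\ge5$.
All three of its families meet $v_x$, and at least one is negative.
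This proves (2).
For (3), first add \eqref{eq:sum} over all $x$ and then argue in the same way.
\end{proof}

\section{Case where all vertices are parallel}\label{sec:par}

Here we suppose that all vertices of $G_T$ are parallel, which includes $t=1$.
Then $\hT$ is non-separating and $b_1(Y)=b_1(M)=1$.

\begin{lemma}\label{lem:alex}
There is a family containing successive edges $e_1,\dots,e_{t+1}$, and these cut $T$ into a disk.
The Alexander polynomial of $Y$ is $g(x)=n(x+x^{-1})-j$ for some integers $n\ge1$ and $j$.
If $n=1$, then $T$ is a fiber of $M$, and the monodromy takes $e_i$ to $e_{i+1}$ for $i\le t$ and has trace $j$ on $H_1(\hT)$.
\end{lemma}

\begin{proof}
All edges are positive, so all faces of $G_Q$ have an even number of sides.
Hence $\sum(n(f)-4\chi(f))>0$, which gives $\nu<2q$.
There are $2tq$ edges, so some family has more than $t$ of them.
By Lemma \ref{lem:strip}, $C=e_1\cup\dots\cup e_t$ and $C'=e_2\cup\dots\cup e_{t+1}$ are essential cycles through all the vertices.
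As $e_{t+1}$ is not parallel to $e_1$ in $T$, it spans the annulus $\hT-C$.
Thus $C,C'$ is a basis of $H_1(\hT)$.

The $t$ bigons extend to an annulus $A$ containing $K$, which runs from $C$ on one side of $\hT$ to $C'$ on the other.
As in Lemma \ref{lem:key}, the complement $U$ of $N(\hT\cup A)$ is a solid torus.
In the infinite cyclic cover of $Y$, let $C_i,C_i'$ be the classes on the $i$-th copy of $\hT$.
The annulus gives $C_i=C'_{i+1}$.
The boundary of the corresponding copy of $U$ has a basis representing $C_i$ and $C_i'+C_{i+1}=C_{i-1}+C_{i+1}$.
Its meridian gives the relation $n(C_{i-1}+C_{i+1})=jC_i$, where $n\ne0$ since $\hT$ is incompressible.
If $n=1$, the curves parallel to $C$ are longitudes of $U$, so $M$ cut along $T$ is a product in which the bigons are vertical.
\end{proof}

\begin{proposition}\label{prop:par}
The vertices of $G_T$ are not all parallel.
\end{proposition}

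\begin{proof}
Write $\alpha=4\lambda\pm\beta$ in $H_1(\partial M)$.
Then $\lambda$ represents the cores of both filling solid tori.
The surjection $\phi\colon H_1(M)\to\Z$ dual to $T$ has $\phi(\beta)=0$ and $\phi(\lambda)=\pm t$.
Let $\zeta^{4t}=1$ and $\zeta^t\ne1$.
The character $\zeta^\phi$ extends over both $Y$ and $L$.
By multiplicativity of Reidemeister torsion, the torsions of $Y$ and of $L$ both have modulus $|\tau(M)|/|\zeta^t-1|$.
Up to factors of modulus one, they equal $g(\zeta)/(\zeta-1)^2$ and $1/((\zeta^a-1)(\zeta^b-1))$, where $a,b$ are fixed integers prime to $4t$; see \cite{Tu}.
Therefore
\begin{equation}\label{eq:torsion}
|g(\zeta)|=\frac{|\zeta-1|^2}{|\zeta^a-1|\,|\zeta^b-1|}.
\end{equation}
In particular, $g(\zeta)$ has norm $\pm1$.

If $t$ is odd, then $\zeta=-1$ and $\zeta=i$ give $|2n+j|=|j|=1$, so $n=1$ and $j=-1$.
Suppose that $t$ is an odd multiple of $2^k$, with $k\ge1$.
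Put $P_0=j$ and $P_{r+1}=P_r^2-2n^{2^{r+1}}$.
For $\zeta$ of order $2^{r+2}$, the norm of $g(\zeta)$ from $\mathbb{Q}(\zeta+\zeta^{-1})$ is $\pm P_r$.
So $|P_{k-1}|=|P_k|=1$, which forces $n=1$ and then $j=\pm1$.

Now take $\zeta=e^{i\theta}$ with $\theta=\pi/(2t)$, so that the right side of \eqref{eq:torsion} is at most $1$.
If $j=-1$, this gives $t=1$.
The monodromy then has order $3$, and $M$ is not hyperbolic.

If $j=1$, then $t$ is even and $0<g(\zeta)=2\cos\theta-1<1$.
So one of the odd numbers $a,b$, say $a$, is not $\pm1$ modulo $4t$, and
$|\zeta^a-1|\ge|\zeta^3-1|=(2\cos\theta+1)|\zeta-1|$.
Thus $4\cos^2\theta-1\le1$, and $t=2$.
The images of $e_1$ and $e_2$ determine the monodromy up to Dehn twists in $\hT-C$, and each twist changes the trace.
One of the two rotations of order $6$ of the hexagon $\hT-(e_1\cup e_2\cup e_3)$ has the required images and has trace $1$.
So the monodromy is periodic, and again $M$ is not hyperbolic.
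\end{proof}

\section{Case of a separating torus with $t=2$}\label{sec:two}

In this section $\hT$ separates and $t=2$.
By \cite[Lemma 5.2]{G1}, $G_T$ has one bundle of loops at each vertex and four negative bundles $E_1,\dots,E_4$, some of them possibly empty.
The cyclic order at $v_1$ is: loops, $E_1$, $E_2$, loops, $E_3$, $E_4$.
Let $x_i$ be the weight of $E_i$.
The two bundles of loops have the same weight $y$, and $2y+\sum x_i=4$.

Identify $\partial v_1$ with $\R/4\Z$, so that the ends of edges are spaced $1/q$ apart and each loop joins $z$ to $-z$.
With $a=(x_1+x_2)/2$, the loops occupy $J=[a,a+y]$ and $-J$.
The bundle $E_i$ occupies an interval $I_i$ of length $x_i$ and center $m_i$, where
\[
m_1=-x_2/2,\qquad m_2=x_1/2,\qquad m_3=2-x_4/2,\qquad m_4=2+x_3/2.
\]
Transfer the coordinate to $\partial v_2$ by the elliptic involution of $\hT$ which exchanges the vertices and preserves each $E_i$.
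An edge of $E_i$ then joins $z$ to $2m_i-z$.
Since the vertices are antiparallel, there are constants $b,w$ such that a black corner of $G_Q$ joins $z$ to $b-z$ and a white corner joins $z$ to $w-z$.
Because $\Delta(\alpha,\beta)=4$, we have $w=b\pm1$.
As no face is one-sided,
\begin{equation}\label{eq:mono}
2m_i\ne w\quad\text{whenever } x_i>0.
\end{equation}

\begin{lemma}\label{lem:types}
There are at least two steps. After renaming, all steps are black, and one of the following holds.
\begin{itemize}
\item[(A)] The steps are among $E_1E_2$, $E_3E_4$ and the step joining the loops. If the last is present, then $b=0$.
\item[(B)] The steps are among $E_1E_4$, $E_2E_3$ and the step joining the loops. If the last is present, then $b=2$.
\end{itemize}
\end{lemma}

\begin{proof}
There are $4q-\nu>q$ bigons, hence at least two steps.
Distinct steps have no common bundle, by Lemma \ref{lem:bounds}(4).
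Let $c\in\{b,w\}$ be the constant for the color of a step.
Going around a bigon gives $2c=0$ for the loop step and $2c=2m_i+2m_j$ for a step $E_iE_j$.
In the second case a corner joins $I_i$ to $I_j$, so $c=m_i+m_j$.
Thus $|c|<1/2$ for $E_1E_2$ and $E_3E_4$, and $|c-2|<1/2$ for $E_1E_4$ and $E_2E_3$.
The lemma follows unless there is a step $E_1E_3$ or $E_2E_4$.
Their constants are $2-(x_2+x_4)/2$ and $2+(x_1+x_3)/2$.

If both are present, then their constants differ, so $\sum x_i=2$.
They account for at most $q$ bigons, so the loop step is present too.
Its color differs from that of one of them, which forces $x_2+x_4=2$ or $x_1+x_3=2$. This is impossible.
So only one is present, say $E_1E_3$, together with the loop step.
If their colors differ, then $x_2=x_4=1$ and $y+(x_1+x_3)/2=1$, so there are at most $q$ bigons.
Hence their colors agree, and $x_2=x_4=0$.
Renaming $E_3$ as $E_4$ gives (B).
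\end{proof}

\begin{lemma}\label{lem:tri}
Every white triangle has a corner with both ends in the same one of the intervals $I_i,\pm J$.
For any such corner, the point $p$ of that interval midway between the ends satisfies $2p=w$, and the opposite side lies in some $E_j$.
We have $m_j=3p-2m_i$ if the interval is $I_i$, and $m_j=3p$ if it is $\pm J$.
\end{lemma}

\begin{proof}
If the sides lay in three distinct $E_i$, then the reflection $z\mapsto w-z$ would move three points of three intervals cyclically, although it reverses cyclic order.
Suppose that two sides are loops, and that their common corner joins $z\in J$ to $w-z\in-J$.
Of the equally spaced points $z+w$, $z$, $z-w$, $z-2w$, the middle two lie in $J$.
The third side has ends $z+w$ and $-(z-2w)$.
So these ends lie in different components of the complement of $J\cup-J$, which is impossible.
This proves the first claim.

If the corner has ends $p\pm\epsilon$, then the opposite side has ends $3p-2m_i\pm\epsilon$ or $3p\pm\epsilon$, respectively.
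\end{proof}

\begin{lemma}\label{lem:heavy}
If two sides of a triangle have size two, then the triangle is white, two of its sides are loops, the loop step is present, and \textup{(A)} holds.
\end{lemma}

\begin{proof}
The triangle is white because all bigons are black.
Suppose that the interval in Lemma \ref{lem:tri} is $I_i$.
Then $E_i$ belongs to a step $E_iE_{i'}$.
In this paragraph, measure from the fixed point of $z\mapsto b-z$ nearest to $p$, so that $p=1/2$.
The centers of $I_i$, $I_{i'}$, $I_j$ are then $\mu$, $-\mu$, $3/2-2\mu$, for some $\mu\in(0,1)$.
No center lies strictly between $-\mu$ and $\mu$, and $\mu\ne1/2$ by \eqref{eq:mono}. Hence $\mu<1/2$.
In (B) the two centers of a step are at least $1$ apart, so (A) holds.
If the other two negative bundles form a step, their centers lie in $[3/2,5/2]$, which misses $3/2-2\mu$.
Otherwise the only other step is the loop step.
Then $x_i=x_{i'}=2\mu$, and $x_i+y>1$ by the count of bigons.
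Also $x_i>1/2$, since $p$ lies inside $I_i=[0,x_i]$.
So the center $3/2-x_i$ of $I_j$ is less than $1$, although it must exceed $x_i+y$.
This is a contradiction.

So the interval is $\pm J$, say $J$, and one of the two loops lies on a bigon.
Let $z$ be its end at the given corner.
If $b=2$, then $2-z$ is an end of a loop, and it lies in $J$ because $y\le1$.
But $w-z\in J$ is at distance $1$ from it, contrary to Lemma \ref{lem:bounds}(1).
\end{proof}

\begin{proposition}\label{prop:two}
If $\hT$ separates, then $t\ne2$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:count}(3), there is a triangle as in Lemma \ref{lem:heavy}, so $b=0$.
Using the symmetries $z\mapsto-z$ and $z\mapsto2-z$, we may assume that $w=1$ and $p=1/2\in J$.
Then $a<1/2$ and $m_j=3/2$, so $j=3$ and $x_4=1$.
By \eqref{eq:mono} we have $m_4\ne5/2$, so $0<x_3<1$.
Hence $E_3E_4$ is not a step, and the edges of $E_3$ and $E_4$ are families of size one.

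Let $k(f)$ be the number of sides of $f$ of size one.
Averaging \eqref{eq:sum} over the two labels gives
\[
\sum_f\bigl(8\chi(f)-2n(f)-k(f)\bigr)=0.
\]
Only the triangles of Lemma \ref{lem:heavy} contribute positively.
Since $5/2$ lies inside $I_4$, they all have $p=1/2$ and $j=3$.
So each contributes $1$, and there are at most $(1-2a)q$ of them.

There are $x_3q$ white corners with both ends in $I_4$, and $x_3=3-2y-2a\ge1-2a$.
None of them belongs to a triangle, since Lemma \ref{lem:tri} would require a center at $7/2-x_3\in(5/2,7/2)$.
A face with $r$ such corners has $k\ge r$, so these corners offset all the positive terms.
The large face has $8\chi-2n<0$, so the sum is negative, a contradiction.
\end{proof}

\section{Generic case}\label{sec:generic}

We may now assume that $G_T$ has vertices of both signs, and that either $\hT$ is non-separating or $t\ge4$.
Let $\Gamma\subset\hT$ be the graph with the vertices of $G_T$ and one edge for each positive bundle.
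As in \cite{GW,LT}, we study its components.
Let $\sigma$ be the number of $S$-steps, and $\sigma_x$ the number of those which meet $v_x$.
We call $v_x$ an \textit{$S$-vertex} if $\sigma_x\ge1$, and \textit{rich} if $\sigma_x\ge2$.
By Lemmas \ref{lem:bounds} and \ref{lem:count}(1), if $s_x$ positive ladders are single at $x$, then
\begin{equation}\label{eq:val}
\deg_\Gamma v_x\ge 4-2\sigma_x+s_x.
\end{equation}

\begin{lemma}\label{lem:disk}
\begin{itemize}
\item[(1)] No cycle of $\Gamma$ bounds a disk with a vertex in its interior. Hence a connected subgraph of $\Gamma$ lying in a disk is simple and outerplanar, and if it has $V\ge2$ vertices, its total degree is at most $4V-6$.
\item[(2)] No two negative bundles bound a disk in $\hT$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $S$-cycles are essential, a disk of either kind has no $S$-vertex in its interior.
For (1), take an innermost counterexample.
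By Lemma \ref{lem:count}(2), it encloses a vertex whose sign is opposite to that of the cycle.
The component of this vertex lies inside the disk and is simple and outerplanar.
But all its degrees are at least $4$, which is impossible.

A disk as in (2) has an interior vertex, because distinct bundles are not parallel.
Take the component of this vertex in the part of $\Gamma$ lying in the disk.
It contains at most one of the two boundary vertices, so all its degrees but one are at least $4$.
This contradicts (1).
\end{proof}

\begin{lemma}\label{lem:S}
We have $\sigma\le3$, and if $\sigma=3$ there is a rich vertex of each sign.
Hence there are at most two $S$-vertices and at most one rich vertex of each sign.
The union of the $S$-cycles through a rich vertex contains essential cycles of two different slopes.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:key}, a black and a white $S$-cycle have different slopes, so they share a vertex.
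Consider two $S$-steps of one color.
If their corners lie in different annuli $A_i$, their M\"obius bands are disjoint and extend to a Klein bottle on that side.
If their corners lie in the same $A_i$, then by Lemma \ref{lem:disk}(2) their four bundles cut $\hT$ into two quadrilaterals.
A neighborhood of two bigons and the arc of $K$ is then a twisted $I$-bundle over a once-punctured Klein bottle, and the quadrilaterals cap it off.
So again there is a Klein bottle on that side.

In the second case there is no room for a third $S$-cycle of that color.
Three disjoint M\"obius bands on one side are impossible too, since two of them would give a Klein bottle in the solid torus complementary to the third.
So each color has at most two $S$-steps, and by Lemma \ref{lem:known}(3) at most one color has two.
The claims follow, because each $S$-cycle has one vertex of each sign.
\end{proof}

Let $O$ be the set of vertices of one sign, and put $m=|O|$.

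\begin{lemma}\label{lem:ann}
Each component of $\Gamma$ is either an isolated rich vertex, or lies in an annulus and contains an essential cycle.
The disk faces of a component contain no vertices.
At most one edge of $\Gamma$ is a loop at a given vertex, and at most two join a given pair of vertices.
Moreover, $\sum_{v_x\in O}s_x\le\min\{2\sigma,4\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:val} and Lemma \ref{lem:S}, a component with $V\ge2$ vertices has total degree at least $4V-5$.
So a component lying in a disk is an isolated rich vertex.
Let $\Lambda$ be any other component.
It lies in an annulus, since otherwise all its faces would be disks and all vertices of the other sign would be rich.
A vertex inside a disk face of $\Lambda$ would be rich, and its $S$-cycles would lie in an annulus, contrary to Lemma \ref{lem:S}.
Hence the disk faces have at least three sides.
By Lemma \ref{lem:count}(2), each vertex of $\Lambda$ has a corner in the remaining, annular face.
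This gives the claims on loops and multiple edges.

Suppose that $\Lambda$ has $V$ vertices and $E$ edges, and that the annular face has $B\ge V$ corners.
There are $E-V$ disk faces, so $2E\ge3(E-V)+B$, that is, $E\le3V-B\le2V$.
Thus the total degree of $O$ is at most $4m$.
If $O$ has a rich vertex, that vertex is either isolated, or a cycle of negative edges crosses its component there, so that $B>V$.
The total degree is then at most $4m-2$.
Now add \eqref{eq:val} over $O$.
\end{proof}

\begin{proposition}
$\hT$ separates.
\end{proposition}

\begin{proof}
Suppose not. Then $\sigma=0$, so no positive ladder is single at any label.
By \eqref{eq:val} and Lemma \ref{lem:ann}, some positive ladder does not consist of loops.
Its tail labels form an interval in $\Z/t$ which is invariant under a non-zero translation, so it has $t$ bundles $E_1,\dots,E_t$.
They form disjoint cycles $C_1,\dots,C_d$ containing all vertices, where $E_i\subset C_i$ with the second index modulo $d$.
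These are essential by Lemma \ref{lem:strip}(1).
For some $i<d$, the cycles $C_i$ and $C_{i+1}$ have opposite signs.
The steps between them give a $K$-band, contrary to Lemma \ref{lem:key}.
\end{proof}

So $t=2m\ge4$, and $O$ consists of the vertices of one parity.
Call a positive ladder \textit{proper} if it does not consist of loops.
Suppose that a proper ladder has $r\ge1$ bundles with ends in $O$.
We call it \textit{full} on $O$ if $r=m$.
If $r<m$, its tails and its heads form two different intervals in the cyclically ordered set $O$.
It is then doubled at no more than $r-1$ vertices of $O$, and single at two or more.
By Lemma \ref{lem:ann}, there are at most two ladders of this kind.

Let $d_x$ be the number of proper ladders doubled at $x$.
By Lemmas \ref{lem:count}(1) and \ref{lem:ann}, either $d_x+\sigma_x\ge2$, or $d_x+\sigma_x=1$ and there is a loop at $v_x$.
In the second case we call $v_x$ \textit{poor}.

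\begin{lemma}\label{lem:poor}
$O$ has at most one poor vertex, and it has none if it has a rich vertex.
\end{lemma}

\begin{proof}
Loops are essential by Lemma \ref{lem:disk}(1).
So a loop meets the $S$-cycles through any rich vertex, which proves the second claim.
By Lemma \ref{lem:bounds}(3), a ladder of loops meets at most one vertex of $O$.
Suppose that $v_x,v_y\in O$ are both poor, and count the $8q$ ends with label $x$ or $y$.
A family of loops has at most two of them.
Any other family has at most two, plus one for each of $x,y$ at which it is doubled.
By Lemma \ref{lem:count}(1), $8q\le2\nu+2q$, contrary to \eqref{eq:nu}.
\end{proof}

\begin{lemma}\label{lem:full}
Some proper ladder $\mathcal F$ is full on $O$, and its bundles with ends in $O$ form one essential cycle $C$.
If another proper ladder has $r\ge2$ bundles with ends in $O$, then $r\le(m-1)/2$.
\end{lemma}

\begin{proof}
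By Lemmas \ref{lem:S} and \ref{lem:poor}, $\sum_{v_x\in O}d_x\ge2m-3$.
The ladders which are not full contribute at most $2(m-2)$, so $\mathcal F$ exists.
Its bundles with ends in $O$ form disjoint cycles, which are essential by Lemmas \ref{lem:strip}(1) and \ref{lem:disk}(1).
By Lemma \ref{lem:bounds}(3), each cycle contains the last of these bundles, so there is just one cycle $C$.
Let $P$ be the path obtained from $C$ by deleting that last bundle.

Let $G_1,\dots,G_r$ be the bundles of the other ladder with ends in $O$, in order.
For $i<r$, the bundle $G_i$ and a subpath of $P$ form a cycle.
By Lemmas \ref{lem:bounds}(3) and \ref{lem:disk}(1), it bounds a disk without interior vertices.
Slide the boundary of this disk two steps along the strips of the two ladders.
We get a curve in $T$ which follows $G_{i+1}$ and a subpath of $C$, of the same length and on the same side of $C$ as before.
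It is null-homotopic in $M$, so it bounds a disk in $T$.

Thus the $G_i$ cut off disks on one side of $C$, along subpaths of a common length $\ell\ge2$, and all run in the same direction along $C$.
No two of the disks are nested, since distinct bundles are not parallel.
Hence $2r\le\ell r\le m$.
If $2r=m$, the subpaths cover $C$, so the tails and the heads of the $G_i$ form the same set.
This is impossible because $r<m$.
\end{proof}

\begin{proposition}\label{prop:generic}
$t=4$.
\end{proposition}

\begin{proof}
Suppose that $m\ge3$.
At most two proper ladders other than $\mathcal F$ meet $O$, and each is doubled at no more than $(m-3)/2$ of its vertices.
So at least three vertices of $O$ have $d_x=1$.
By Lemmas \ref{lem:S} and \ref{lem:poor}, these are two $S$-vertices $v,v'$ and a third vertex which has a loop.

Cut $\hT$ along $C$ to get an annulus.
The loop cuts off a disk without interior vertices along one boundary circle.
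So all negative edges at $v$ and $v'$ start from the other circle.
The $S$-cycle through $v$ is essential, so it cuts off a disk which has $v'$ on its boundary.
The $S$-cycle through $v'$ lies in this disk and misses $v$.
It is therefore inessential, a contradiction.
\end{proof}

\section{A special case: $t=4$}\label{sec:four}

By Lemma \ref{lem:full}, each sign has a full ladder.
Such a ladder has at least three bundles, and at most two bundles join two parallel vertices.
So the two ladders coincide, and we may label the bundles of $\mathcal F$ as
\[
F_1=(1,3),\qquad F_2=(2,4),\qquad F_3=(3,1),\qquad F_4=(4,2).
\]
All other positive bundles consist of loops, and their ladders have at most two bundles.
Let $A_1$ and $A_3$ be black.
The cycles $C=F_1\cup F_3$ and $C'=F_2\cup F_4$ bound a black $K$-band.
They cut $\hT$ into annuli $R_1,R_2$, each of which has room for at most four further bundles.
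In $R_i$, at most two bundles join a given vertex of $C$ to a given vertex of $C'$.
If there are two, they cut $R_i$ into two quadrilaterals and separate the other two vertices.

By Lemma \ref{lem:count}(3), there is a triangle $\Theta$ whose sides have total size at least $9$.
Any two of its sides have total size at least $5$.
By Lemma \ref{lem:ladder}(2), each side lies in an end bundle of its ladder.

\begin{lemma}\label{lem:theta}
The sides of $\Theta$ are an edge of $\mathcal F$, a loop and a negative edge.
\end{lemma}

\begin{proof}
Suppose that two sides lie in the two different end bundles of one ladder.
Since colors alternate, the ladder has even length, hence length four.
So it is $\mathcal F$ or, by Lemma \ref{lem:bounds}(3), it has the form
\[
(i,i+1),\qquad(i+1,i),\qquad(i+2,i+3),\qquad(i+3,i+2).
\]
In both cases the common corner joins two tails or two heads.
The two families then have at least five consecutive ends at one vertex of $G_Q$, and two of these belong to the same end of the same bundle.
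That bundle has more than $q$ edges, which is impossible.

Suppose that all three sides are negative.
There are at most eight negative bundles, so two sides belong to the same ladder, and hence to the same bundle.
Then all corners of $\Theta$ lie in one annulus, say $A_3$, and all sides join $v_3$ to $v_4$.
By Lemma \ref{lem:bounds}(3), the ladder of each side has at most three bundles.
So it has exactly three, and two of them join $v_1$ to $v_2$.
The three sides are not all in one bundle, since a Scharlemann cycle lying in a disk would give $Y$ a lens space summand \cite{CGLS}.
So four bundles join $v_1$ to $v_2$.
These separate $v_3$ from $v_4$ in both annuli, a contradiction.

Thus two sides are positive, and they join vertices of opposite parities.
They do not both belong to $\mathcal F$, by the first paragraph, and their sizes are too large for both to be loops.
\end{proof}

Using the relabelings $i\mapsto5-i$ and $i\mapsto i+2$, we may assume that $\Theta$ has a side in $F_4$ and a side which is a loop at $v_3$.
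Its third side then lies in the first bundle of a ladder $\mathcal E$ consisting of
\[
E_1=(1,2),\qquad E_2=(2,1),\qquad E_3=(3,4),\qquad\text{and possibly } E_4=(4,3).
\]
The sides in $F_4$ and $E_1$ both have size at least three.

Let the loop lie in $R_2$.
It prevents any other bundle in $R_2$ from reaching $v_1$.
So $E_1,E_2\subset R_1$, and all bundles joining $v_3$ to $v_4$ lie in $R_2$.
Consider the quadrilateral of $R_1-(E_1\cup E_2)$ which contains $v_3$.
Its possible diagonals are a loop at $v_1$ and a bundle joining $v_3$ to $v_2$.
Let $d\ge0$ be the weight of the latter, and let $p$ be the sum of the weights of $F_1$ and $F_3$.

Identify each $\partial v_i$ with $\R/4\Z$, with ends spaced $1/q$ apart.
Since $\Delta(\alpha,\beta)=4$, we can do this so that corners in $A_1,A_2,A_3$ preserve the coordinate, while a corner in $A_4$ joins $z\in\partial v_4$ to $z+1\in\partial v_1$.
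The sum of the head and tail coordinates is constant on a positive bundle, and their difference is constant on a negative bundle.

\begin{lemma}\label{lem:pd}
$p=1$ and $d=0$.
\end{lemma}

\begin{proof}
If the sum is $c$ on $F_1$, then it is $c$ on $F_2$ and $c+1$ on $F_3$.
Let $z_1$ and $z_3$ be the centers of the tails of $F_1$ and $F_3$, and put $\delta=c-z_1-z_3$.
The displacement from the center of the tails of $C$ to the center of its heads is $\delta$ at $v_3$ and $\delta+1$ at $v_1$.
These centers are $p/2+d$ apart through $R_1$ at $v_3$, and $p/2$ apart through $R_2$ at $v_1$.
Since $v_1$ and $v_3$ are parallel, the positive direction from tails to heads leads through the same annulus at both.

If this annulus is $R_1$, then $\delta=p/2+d$ and $\delta+1=-p/2$ modulo $4$.
So $p+d=3$, and all three weights equal $1$.
On $v_3$, translation by $1$ then takes the tails of $F_3$ to the ends of the diagonal.
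But the corner of $\Theta$ in $A_4$ joins a tail $z$ of $F_4$ to a tail $z+1$ of $E_1$.
Following the two families, we find a tail $z$ of $F_3$ and a tail $z+1$ of $E_3$ on $v_3$.
This is a contradiction.

So the annulus is $R_2$, and the same calculation gives $p+d=1$.
If $d>0$, there is no loop at $v_1$.
Then $v_1$ meets only $F_1,F_3,E_1,E_2$ and at most one bundle going to $v_4$.
These have total weight at most $p+3<4$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:four}
$t\ne4$.
\end{proposition}

\begin{proof}
There is no $S$-step with corners in $A_4$, because at most one bundle joins $v_4$ to $v_1$.
One with corners in $A_2$ would be white and, as $d=0$, its cycle would lie in $R_2$ and have the slope of $C$.
Lemma \ref{lem:key} forbids this.
One with corners in $A_1$ or $A_3$ involves $E_1$ or $E_3$.
Every negative ladder with three or more bundles has an $S$-step.
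So $\mathcal E$ and $\mathcal F$ are the only ladders with three or more bundles.

The sum of $(\text{size}-2)$ over all families is $8q-2\nu>2q$.
For a family in $\mathcal F$, this term is at most its number of edges in $F_1\cup F_3$, so these families contribute at most $pq=q$.
Let $Nq$ and $N'q$ be the numbers of bigons in the steps $E_1E_2$ and $E_3E_4$.
The families in $\mathcal E$ contribute at most $(N+N')q$.
Hence $N+N'>1$, and in particular $E_4$ is present.

Let $\tau$ be the head coordinate minus the tail coordinate on $E_1$.
This difference is $\tau$ on $E_2$, and $\tau-1$ on $E_3$ and $E_4$.
Since $d=0$, the tails of $E_2$ and the heads of $E_1$ fill adjacent intervals on $v_2$, each of length at most $1$.
Translation by $\tau$ carries $Nq$ of these tails to heads.
So the distance from $\tau$ to $2\Z$ is at least $N$.
The ends of $E_3$ and $E_4$ fill adjacent intervals on $v_4$, because the loop at $v_3$ is the diagonal of the quadrilateral between them.
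So the distance from $\tau-1$ to $2\Z$ is at least $N'$.
The two distances add up to $1$, contradicting $N+N'>1$.
\end{proof}

Propositions \ref{prop:par}, \ref{prop:two}, \ref{prop:generic} and \ref{prop:four} show that $\Delta(\alpha,\beta)\ne4$, which completes the proof of Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{B} K. L. Baker, \textit{Once-punctured tori and knots in lens spaces}, Comm. Anal. Geom. \textbf{19} (2011).

\bibitem{BCSZ} S. Boyer, M. Culler, P. B. Shalen and X. Zhang, \textit{Characteristic subsurfaces and Dehn filling}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem{BGZ} S. Boyer, C. McA. Gordon and X. Zhang, \textit{Characteristic submanifold theory and toroidal Dehn filling}, Adv. Math. \textbf{230} (2012).

\bibitem{BZ} S. Boyer and X. Zhang, \textit{On Culler--Shalen seminorms and Dehn filling}, Ann. of Math. \textbf{148} (1998).

\bibitem{CGLS} M. Culler, C. McA. Gordon, J. Luecke and P. B. Shalen, \textit{Dehn surgery on knots}, Ann. of Math. \textbf{125} (1987).

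\bibitem{Ga} D. Gabai, \textit{Foliations and the topology of $3$-manifolds. III}, J. Differential Geom. \textbf{26} (1987).

\bibitem{G1} C. McA. Gordon, \textit{Boundary slopes of punctured tori in $3$-manifolds}, Trans. Amer. Math. Soc. \textbf{350} (1998).

\bibitem{G2} C. McA. Gordon, \textit{Toroidal Dehn surgeries on knots in lens spaces}, Math. Proc. Cambridge Philos. Soc. \textbf{125} (1999).

\bibitem{G3} C. McA. Gordon, \textit{Small surfaces and Dehn filling}, Proceedings of the Kirbyfest, Geom. Topol. Monogr. \textbf{2} (1999).

\bibitem{GLi} C. McA. Gordon and R. A. Litherland, \textit{Incompressible planar surfaces in $3$-manifolds}, Topology Appl. \textbf{18} (1984).

\bibitem{GL1} C. McA. Gordon and J. Luecke, \textit{Dehn surgeries on knots creating essential tori, I}, Comm. Anal. Geom. \textbf{3} (1995).

\bibitem{GL2} C. McA. Gordon and J. Luecke, \textit{Non-integral toroidal Dehn surgeries}, Comm. Anal. Geom. \textbf{12} (2004).

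\bibitem{GW} C. McA. Gordon and Y.-Q. Wu, \textit{Toroidal and annular Dehn fillings}, Proc. London Math. Soc. \textbf{78} (1999).

\bibitem{JLOT} G. T. Jin, S. Lee, S. Oh and M. Teragaito, \textit{$P^2$-reducing and toroidal Dehn fillings}, arXiv:math/0011057.

\bibitem{L} S. Lee, \textit{Lens spaces and toroidal Dehn fillings}, Math. Z. \textbf{267} (2011).

\bibitem{LT} S. Lee and M. Teragaito, \textit{Boundary structure of hyperbolic $3$-manifolds admitting annular and toroidal fillings at large distance}, arXiv:math/0501316.

\bibitem{MPR} B. Martelli, C. Petronio and F. Roukema, \textit{Exceptional Dehn surgery on the minimally twisted five-chain link}, arXiv:1109.0903.

\bibitem{O} S. Oh, \textit{Reducible and toroidal $3$-manifolds obtained by Dehn fillings}, Topology Appl. \textbf{75} (1997).

\bibitem{OZ} R. P. Osborne and H. Zieschang, \textit{Primitives in the free group on two generators}, Invent. Math. \textbf{63} (1981).

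\bibitem{R} F. Roukema, \textit{Exceptional slopes on manifolds of small complexity}, arXiv:1210.1824.

\bibitem{Th} A. Thompson, \textit{Thin position and the recognition problem for $S^3$}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{Tu} V. Turaev, \textit{Introduction to combinatorial torsions}, Birkh\"auser, 2001.

\bibitem{W} Y.-Q. Wu, \textit{Dehn fillings producing reducible manifolds and toroidal manifolds}, Topology \textbf{37} (1998).

\end{thebibliography}

\end{document}
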